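\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\pr}{pr}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Equality cases in Viterbo's inequality]{Equality cases in Viterbo's inequality for simplices and parallelotopes are symplectic balls}
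\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Viterbo's conjecture, Lagrangian product, Permutohedron, Symplectic ball.}

\begin{abstract}
We prove, in every dimension, that the Lagrangian product of a convex body with a simplex or a parallelotope attains equality in Viterbo's inequality if and only if its interior is symplectomorphic to a ball. We also find all such products. For the simplex, they come from the Vorono\u{\i} cells of graph Laplacians and their limits. In particular, the product of a permutohedron and a simplex is a symplectic ball, which answers a question of Balitskiy.
\end{abstract}

\maketitle

\section{Introduction}

Viterbo's conjecture~\cite{Vit}, stated for the Hofer--Zehnder capacity, has two parts. The first is the inequality
\begin{equation}\label{eq:vit}
\vol(X)\ge \frac{c_{HZ}(X)^n}{n!}
\end{equation}
for convex bodies $X\subset\R^{2n}$. The second says that equality holds only for symplectic balls. Haim-Kislev and Ostrover showed that both parts fail in general~\cite{HKO} (for the second, see Remark~1.8 there). So one asks for which classes of bodies they hold.

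Balitskiy~\cite{Bal} proved~\eqref{eq:vit} for the Lagrangian products $K\times T$, where $K\subset\R^n$ is any convex body and $T$ is a simplex or a parallelotope. He also proved that equality holds for the product $P_n\times\triangle_n^\circ$ of a regular permutohedron and a suitably placed regular simplex, and asked whether this product is a symplectic ball~\cite[Question~4.4]{Bal}.

Ostrover, Ramos and Sepe~\cite{ORS} used the Toda lattice to show that the product of the Vorono\u{\i} cell of the root lattice $A_n$ with a certain simplex is a ball. This answers the question for $n=2$; for $n\ge3$ that cell is not a permutohedron. Rudolf~\cite{Rud} listed the equality cases for $n=2$ and proved that those with a parallelogram factor are balls, leaving open the family of hexagons paired with a triangle. Further planar cases of~\eqref{eq:vit} are established in~\cite{BMP}. For products of two centrally symmetric bodies, the Gromov width has recently been computed in all dimensions~\cite{OAI,Sym}. These last results do not apply to a simplex.

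We prove the second part of the conjecture for both of Balitskiy's families. That is, for every $n$, every convex body $K\subset\R^n$, and every simplex or parallelotope $T$,
$$
\vol(K\times T)=\frac{c_{HZ}(K\times T)^n}{n!}
\quad\Longleftrightarrow\quad
\inte(K\times T)\ \text{is symplectomorphic to an open ball.}
$$
We also determine the bodies $K$ for which this happens. For a simplex (Theorem~\ref{thm:simplex}) they form the closure of a family with $\binom{n+1}{2}-1$ parameters, indexed by weighted graphs on $n+1$ vertices. The complete graph gives $P_n$, so the answer to Balitskiy's question is positive for all $n$. The cycle gives the ball of~\cite{ORS}, and the case $n=2$ gives all of Rudolf's hexagons.

Sections~\ref{sec:covers} and~\ref{sec:perm} introduce coverings and weighted permutohedra. In Section~\ref{sec:simplex} we classify the equality cases for a simplex. Section~\ref{sec:embed} contains the main construction, an embedding of the ball. In Section~\ref{sec:exact} we turn it into a symplectomorphism. Parallelotopes are treated in Section~\ref{sec:cube}. We do not determine the Gromov width of $K\times T$ for general $K$; see Corollary~\ref{cor:sym} and Question~\ref{q:strong}.

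\section{Billiards and coverings}\label{sec:covers}

We use the forms $\omega=\sum dp_j\wedge dq_j$ on $\R^{2n}$ and $dx\wedge dy$ on $\C$. Hamilton's equations read $\dot p=\partial_qH$, $\dot q=-\partial_pH$, $\dot z=-i\nabla_zH$. Inner products on $\C$ are real. Put
$$
B=\{z\in\C^n:\pi|z|^2<1\},\qquad
\triangle=\Big\{p\ge0:\sum p_j\le1\Big\},\qquad
\square=[-\tfrac12,\tfrac12]^n.
$$
Up to an affine symplectic map, we may assume that $T=\triangle$ or $T=\square$. An \emph{embedding} of a compact set means a symplectic embedding of some neighborhood of it. An \emph{isotopy} is a smooth path of embeddings.

Write $\|q\|_T=\max_{p\in T}\langle p,q\rangle$. We use the billiard description of the capacity in the following form.

\begin{theorem}[\cite{AO,BB,ABKS,Rud2}]\label{thm:billiard}
For convex bodies $K,T\subset\R^n$, we have $c_{HZ}(K\times T)\ge1$ if and only if every closed polygonal line of $\|\cdot\|_T$-length at most $1$ lies in a translate of $K$.
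\end{theorem}

For a finite set $E$ and $A\subset E$, let $\one_A\in\R^E$ be the indicator vector, and let $e_k=\one_{\{k\}}$. Put $V_E=\R^E/\R\one_E$, and let $\Lambda_E$ be the image of $\Z^E$. Volume is normalized so that $\Lambda_E$ has covolume $1$. The dual space $V_E^*$ consists of the vectors with zero sum. For $E=\{0,\dots,n\}$ we identify $(V_E,\Lambda_E)$ with $(\R^n,\Z^n)$ by setting $q_0=0$.

For a linear order $\prec$ on $E$, let
$$
\sigma_\prec=\conv\{-\one_A: A\text{ is an initial segment of }\prec\}.
$$
These simplices and their lattice translates form the standard triangulation of $\R^n$.

\begin{definition}
A convex body $K\subset V_E$ is a \emph{cover} if it contains a translate of every $\sigma_\prec$.
\end{definition}

The vertices of $\sigma_\prec$ form a closed line with edges $-e_0,\dots,-e_n$ in some order, and its $\|\cdot\|_\triangle$-length is $1$. Hence $K$ is a cover whenever $c_{HZ}(K\times\triangle)\ge1$. The next fact is~\cite[Lemma~5.3]{Bal}, applied to the standard triangulation.

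\begin{fact}\label{fact:cover}
Every cover satisfies $K+\Lambda_E=V_E$. In particular $\vol K\ge1$, and the lattice translates of a cover of volume $1$ have disjoint interiors.
\end{fact}

\section{Weighted permutohedra}\label{sec:perm}

A \emph{Laplacian} on $E$ is an operator $(Lq)_i=\sum_jc_{ij}(q_i-q_j)$ with weights $c_{ij}=c_{ji}\ge0$. It is \emph{connected} if the graph of its nonzero weights is connected. It is \emph{positive} if $c_{ij}>0$ for all $i\ne j$. Put $Q(q)=\frac12\langle Lq,q\rangle$.

\begin{definition}
For connected $L$, the \emph{weighted permutohedron} is
$$
P_L=\big\{q\in V_E:\ \langle L\one_A,q\rangle\le\tfrac12\langle L\one_A,\one_A\rangle\ \text{ for all }A\subset E\big\}.
$$
We denote by $\mathcal P_E$ the set of Hausdorff limits of the bodies $P_L$ with positive $L$.
\end{definition}

The defining inequalities can be written as $Q(q)\le Q(q-\one_A)$. Equal weights give the regular permutohedron. The star centered at $0$ gives $\square$. The following fact is classical; see~\cite{CS} on lattices of Vorono\u{\i}'s first kind.

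\begin{fact}\label{fact:voronoi}
$P_L$ is the Vorono\u{\i} cell of $\Lambda_E$ with respect to $Q$.
\end{fact}

\begin{proof}
Any $v\in\Lambda_E$ is a sum $\sum_k\one_{A_k}$ over a chain of sets, and $\langle L\one_A,\one_{A'}\rangle\ge0$ for $A\subset A'$. So for $q\in P_L$ we get $\langle Lv,q\rangle\le\sum_kQ(\one_{A_k})\le Q(v)$, that is, $Q(q)\le Q(q-v)$. The converse inclusion is clear.
\end{proof}

Thus each body in $\mathcal P_E$ is origin-symmetric and has volume $1$, and its lattice translates have disjoint interiors.

We need a description of the limits. Let $L_1,\dots,L_\ell$ be Laplacians with connected sum. Call $A\subset E$ \emph{$k$-admissible} if $L_1\one_A=\dots=L_{k-1}\one_A=0$. This means that $A$ is a union of components of the graph of $L_1+\dots+L_{k-1}$. Define the origin-symmetric set
$$
P(L_1,\dots,L_\ell)=\big\{q:\langle L_k\one_A,q\rangle\le\tfrac12\langle L_k\one_A,\one_A\rangle\ \text{for all $k$ and all $k$-admissible $A$}\big\}.
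$$

\begin{lemma}\label{lem:limit}
If $P=P(L_1,\dots,L_\ell)$ is a convex body of volume $1$, then $P\in\mathcal P_E$. In particular, $P_L\in\mathcal P_E$ for every connected $L$.
\end{lemma}

\begin{proof}
Put $L(\eps)=\sum_k\eps^kL_k+\eps^{\ell+1}L_*$ with $L_*$ positive. For $k$-admissible $A$ we have $\eps^{-k}L(\eps)\one_A\to L_k\one_A$ as $\eps\to0$. So every nontrivial inequality defining $P$ is a limit of inequalities valid on $P_{L(\eps)}$. Hence $P_{L(\eps)}\subset(1+o(1))P$. Since the volumes are equal, $P_{L(\eps)}\to P$.
\end{proof}

\section{Equality cases for a simplex}\label{sec:simplex}

Our main result is the following.

\begin{theorem}\label{thm:simplex}
Let $K\subset\R^n$ be a convex body and $E=\{0,\dots,n\}$. The following are equivalent.
\begin{enumerate}
\item $K\times\triangle$ attains equality in~\eqref{eq:vit}.
\item $K$ is a positive homothet of a body in $\mathcal P_E$.
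\item $\inte(K\times\triangle)$ is symplectomorphic to an open Euclidean ball.
\end{enumerate}
\end{theorem}

By~\cite[Theorem~4.1]{Bal}, the product $P_n\times\triangle_n^\circ$ satisfies (1) and has capacity $(n+1)^2$. So we obtain the answer to Balitskiy's question.

\begin{corollary}
For every $n$, the interior of $P_n\times\triangle_n^\circ$ is symplectomorphic to the open ball of capacity $(n+1)^2$.
\end{corollary}

The implication (3)$\Rightarrow$(1) is clear, and (2)$\Rightarrow$(3) is proved in Sections~\ref{sec:embed} and~\ref{sec:exact}. To prove (1)$\Rightarrow$(2), scale $K$ so that $c_{HZ}(K\times\triangle)=1$. Then $K$ is a cover of volume $1$. It remains to combine Lemma~\ref{lem:limit} with the next proposition.

\begin{proposition}
Every cover $K\subset V_E$ of volume $1$ is a translate of some $P(L_1,\dots,L_\ell)$.
\end{proposition}

\begin{proof}
We use induction on $|E|$. For $|E|=1$ take $\ell=0$. Note that a cover contains a translate of every segment $[0,\one_A]$.

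\emph{Step 1: the first Laplacian.} Call $x$ a \emph{$\prec$-point} if $x+\sigma_\prec\subset K$. For an initial segment $A$, the point $x-\one_A$ is then a $\prec'$-point, where $\prec'$ is obtained by moving $A$ to the end. So the convex hull of all $\prec$-points, over all orders, is a cover contained in $K$. By Fact~\ref{fact:cover} it equals $K$.

The bodies $K$ and $K+e_k$ have disjoint interiors. Hence there is a nonzero $N_k=(N_{kj})_j\in V_E^*$ such that the width of $K$ in the direction $N_k$ is at most $N_{kk}$. Then $N_{kk}>0$. Testing on $[0,e_k+e_j]$ gives $N_{kj}\le0$ for $j\ne k$.

Let $x$ be a $\prec$-point and $A=\{j:j\prec k\}$. Both $x-\one_A$ and $x-\one_A-e_k$ lie in $K$, so the former maximizes $N_k$ on $K$. With $h_k=\max_KN_k$, this gives
\begin{equation}\label{eq:vertex}
\langle N_k,x\rangle=h_k+\sum_{j\prec k}N_{kj}.
\end{equation}

The matrix $(-N_{kj})$ generates a Markov chain. A stationary distribution $\mu$ of this chain satisfies $\sum_k\mu_kN_k=0$. Put $a_{kj}=-\mu_kN_{kj}\ge0$ for $j\neq k$. Multiplying~\eqref{eq:vertex} by $\mu_k$ and summing, we see that $\sum_{j\prec k}a_{kj}$, taken over all ordered pairs, does not depend on $\prec$. Swapping two neighbors in the order gives $a_{kj}=a_{jk}$.

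Let $J$ be a component with $|J|\ge2$ of the graph with weights $a_{kj}$. Let $L_1$ have these weights on $J$ and zero weights elsewhere. For $k\in J$, equation~\eqref{eq:vertex} becomes
$$
(L_1x)_k=y_k+\frac12\sum_{j\succ k}a_{kj}-\frac12\sum_{j\prec k}a_{kj},
$$
where $y$ does not depend on $x$ or $\prec$. The vector $y$ has zero sum on $J$, so after translating $K$ we may assume $y=0$. Summing over $k\in A$ gives $\langle L_1\one_A,x\rangle\le\frac12\langle L_1\one_A,\one_A\rangle$. Therefore the restriction map $\pr:V_E\to V_J$ sends $K$ into $P_{L_1}\subset V_J$.

\emph{Step 2: splitting.} The kernel of $\pr$ is $V_{E'}$, where $E'$ is obtained from $E$ by contracting $J$ to a point. Over an interior point of $\pr K$, the $\Lambda_{E'}$-translates of the fiber of $K$ have disjoint relative interiors. So each such fiber has volume at most $1$. Since $\vol K=\vol P_{L_1}=1$, we get $\pr K=P_{L_1}$, and all these fibers have volume $1$.

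By the equality case of the Brunn--Minkowski inequality, the fibers are translates of one body $K'$, and the translation depends affinely on the base point. Hence
$$
K=\{q:\pr q\in P_{L_1},\ rq\in K'\}
$$
for a linear projection $r:V_E\to V_{E'}$. Each simplex $\sigma_\prec$ for $E'$ is a face of one for $E$. Applying $r$, we see that $K'$ is a cover of volume $1$. By induction, after translating $K$ along $V_{E'}$, we have $K'=P(L_2',\dots,L_\ell')$. Now $K=-K$, so $\frac12\one_A\in K$ for all $A\subset E$.

\emph{Step 3: lifting.} Fix $k\ge2$. Let $S$ range over the components of $L_2'+\dots+L_{k-1}'$, regarded as subsets of $E$. Put $N_S=r^*L_k'\one_S\in V_E^*$. Then $\sum_SN_S=0$, and $\langle N_S,\one_{S'}\rangle=\langle L_k'\one_S,\one_{S'}\rangle$ is symmetric in $S$ and $S'$. On $K$ we have $\langle N_S,q\rangle\le\frac12\langle N_S,\one_S\rangle$. Taking $q=\frac12\one_{S\cup\{j\}}$ shows that $(N_S)_j\le0$ for $j\notin S$.

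Define $L_k$ by the weights
$$
c_{ij}=\frac{(N_{S'})_i\,(N_S)_j}{|\langle N_S,\one_{S'}\rangle|},\qquad i\in S,\ j\in S'\ne S.
$$
We put $c_{ij}=0$ if the denominator vanishes, or if $i$ and $j$ lie in the same $S$. Then $(L_k\one_S)_j=(N_S)_j$ for $j\notin S$. Since both families sum to zero, $L_k\one_S=N_S$. In particular, $L_k$ and $L_k'$ join the same pairs of components. By induction on $k$, the sets $S$ are exactly the components of $L_1+\dots+L_{k-1}$. Thus $K=P(L_1,\dots,L_\ell)$.
\end{proof}

\section{Embedding the ball}\label{sec:embed}

For $p\ge0$ put $w(q,p)=\sqrt{p/\pi}\,e^{2\pi iq}$, and use the same letter for this map applied in every coordinate. It is a local symplectomorphism where $p>0$. For $K\in\mathcal P_E$ it embeds $\inte(K\times\triangle)$ into $B$. We construct an approximate inverse.

\begin{theorem}\label{thm:embed}
Let $L$ be a positive Laplacian, $U$ a neighborhood of $P_L\times\triangle$, and $Z\subset\inte(P_L\times\triangle)$ a compact set. Then there is an embedding $\varphi:\overline B\to U$ with $\varphi\circ w=\id$ on $Z$.

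The same holds smoothly in $\tau$ for a segment $L_\tau$, $\tau\in[0,1]$, of positive Laplacians, with $U$ and $Z$ taken in $[0,1]\times\R^{2n}$.
\end{theorem}

When $P_L$ is replaced by a cube, one opens a slit in each coordinate disc, as in~\cite{Sch,LMS}. We also open one slit at a time, but the position of each slit depends on the other coordinates. The intermediate domains are defined by a minimization problem, chosen so that the characteristics of each slit stay in the domain.

\subsection*{The intermediate domains}
For $0\le m\le n$ let $E_m=\{0,m+1,\dots,n\}$. Let $M_m=\C^m\times\R^{2(n-m)}$, with coordinates $z_j$ for $j\le m$ and $q_k,p_k$ for $k>m$. As before, $q_0=0$. Put $\rho=\pi|z|^2+\sum_{k>m}p_k$. Given constants $R_1,\dots,R_m>0$ and $A\subset E_m$, define
\begin{equation}\label{eq:G}
G^m_A(z,q)=\min\Big\{Q(\theta)-\sum_{j\le m}R_j\langle z_j,e^{2\pi i\theta_j}\rangle:\ \theta\in\R^E,\ \theta|_{E_m}=q-\one_A\Big\}.
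\end{equation}
If $\theta$ is a minimizer for $A=\varnothing$, then $\theta-\one_E$ is a minimizer for $A=E_m$, and $G^m_{E_m}=G^m_\varnothing$. Set
$$
C_m=\{(z,q):G^m_\varnothing\le G^m_A\ \text{for all }A\subset E_m\},
$$
$$
Y_m=\{(z,q,p)\in M_m:(z,q)\in C_m,\ p\ge0,\ \rho\le1\}.
$$
Then $Y_0=P_L\times\triangle$ and $Y_n=\overline B$. Let $W_m:M_{m-1}\cap\{p_m\ge0\}\to M_m$ be the map that replaces $(q_m,p_m)$ by $z_m=w(q_m,p_m)$.

\begin{lemma}\label{lem:close}
Fix $R_1,\dots,R_{m-1}$, and suppose that $Y_{m-1}$ is compact. Then $Y_m$ is compact, and it lies in any given neighborhood of $W_m(Y_{m-1})$ once $R_m$ is large.
\end{lemma}

\begin{proof}
Take a point of $Y_m$. Let $\theta$ be a minimizer for $G^m_\varnothing$ at this point, and put $t=\theta_m$. Let $y\in M_{m-1}$ be obtained by replacing $z_m$ with $(q_m,p_m)=(t,\pi|z_m|^2)$. Put $a=R_m\langle z_m,e^{2\pi it}\rangle$. For $A\subset E_{m-1}$, periodicity gives
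$$
G^{m-1}_\varnothing(y)-a=G^m_\varnothing\le G^m_{A\setminus\{m\}}\le G^{m-1}_A(y)-a.
$$
So $y\in Y_{m-1}$.

Now compare $t$ with an $s\in[t,t+1]$ such that $z_m=|z_m|e^{2\pi is}$. We find that $R_m|z_m|-a$ is at most the increment of $G_\varnothing^{m-1}$ from $q_m=t$ to $q_m=s$. By compactness, this is bounded independently of $R_m$. The squared distance from our point to $W_m(y)$ is $2|z_m|(|z_m|-a/R_m)=O(1/R_m)$.
\end{proof}

The next lemma is an instance of Topkis's monotonicity principle~\cite{Top}.

\begin{lemma}\label{lem:order}
Let $A\subsetneq A'\subset E_m$, and let $\theta,\theta'$ be any minimizers for $G^m_A$ and $G^m_{A'}$ at the same point. Then $\theta\ge\theta'$ coordinatewise.
\end{lemma}

\begin{proof}
Put $d=\theta-\theta'$. The coordinatewise maximum $\theta\vee\theta'$ and minimum $\theta\wedge\theta'$ satisfy the constraints for $A$ and $A'$, respectively. Passing to this pair does not change the total of the periodic terms in~\eqref{eq:G}. On the other hand,
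$$
Q(\theta)+Q(\theta')-Q(\theta\vee\theta')-Q(\theta\wedge\theta')=\sum_{i\ne j}c_{ij}d_i^+d_j^-.
$$
By minimality this sum is zero. Since $d^+\ne0$ and $L$ is positive, $d^-=0$.
\end{proof}

Let $\kappa=\min_{i\ne j}c_{ij}$. Let $\theta,\theta'$ be minimizers for $\varnothing$ and for a nonempty $A\subsetneq E_m$. By the lemma, $d=\theta-\theta'$ lies in $[0,1]^E$, and it equals $\one_A$ on $E_m$. Hence
\begin{equation}\label{eq:signs}
(Ld)_k\ge\kappa\quad(k\in A),\qquad (Ld)_k\le-\kappa\quad(k\in E_m\setminus A).
\end{equation}

The functions $G^m_A$ are locally Lipschitz. Each minimizer $\theta$ gives a smooth function touching $G^m_A$ from above, whose gradient $\xi(\theta)$ has components
$$
\xi_j=-R_je^{2\pi i\theta_j}\quad(j\le m),\qquad \xi_k=(L\theta)_k\quad(k>m).
$$
Let $\partial G^m_A$ be the convex hull of these gradients. It is compact and depends upper semicontinuously on the point. Along a Lipschitz curve $\gamma$, touching from above gives, at almost every time,
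\begin{equation}\label{eq:chain}
\frac{d}{ds}G^m_A(\gamma)=\langle\xi,\dot\gamma\rangle\quad\text{for \emph{every} }\xi\in\partial G^m_A(\gamma).
\end{equation}

\subsection*{The slit}
Fix $m\ge1$, and write $G_A$, $C$, $Y$ for $G_A^{m-1}$, $C_{m-1}$, $Y_{m-1}$. Put $t=q_m$ and $b=(z,q_{m+1},\dots,q_n)$, and let
$$
H=G_\varnothing-G_{\{m\}}.
$$
By~\eqref{eq:signs} and~\eqref{eq:chain}, $H$ is Lipschitz and increases in $t$ with slope at least $\kappa$. So its zero set is the graph $t=f(b)$ of a Lipschitz function.

\begin{lemma}\label{lem:fiber}
For each $b$, the set $\{t:(b,t)\in C\}$ is empty or a segment in $[f(b)-1,f(b)]$. If it contains $f(b)-1$ or $f(b)$, it is the whole of $[f(b)-1,f(b)]$. This happens exactly when $G_A\ge G_\varnothing$ at $(b,f(b))$ for all $A\ni m$.
\end{lemma}

\begin{proof}
For nonempty $A\subsetneq E_{m-1}$, the function $G_A-G_\varnothing$ is strictly decreasing in $t$ if $m\in A$, and strictly increasing otherwise. For $m\notin A$ we have $G_{A\cup\{m\}}(b,t)=G_A(b,t-1)$, and therefore
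$$
(G_{A\cup\{m\}}-G_\varnothing)(b,f(b))=(G_A-G_\varnothing)(b,f(b)-1).
$$
So the inequalities for $\{m\}$ and for its complement say that $t\le f(b)$ and $t\ge f(b)-1$. Also, the inequalities with $m\in A$ hold at $f(b)$ if and only if those with $m\notin A$ hold at $f(b)-1$. In that case, by monotonicity, all of them hold in between.
\end{proof}

Call a Lipschitz curve in $\{H=0\}\subset M_{m-1}$ \emph{descending} if $q$ is constant on it and, at almost every time,
\begin{equation}\label{eq:desc}
\dot z_j=i(\xi_j-\xi_j')\quad(j<m),\qquad \dot p_k=-(\xi_k-\xi'_k)\quad(k\ge m)
\end{equation}
for some $\xi\in\partial G_\varnothing$ and $\xi'\in\partial G_{\{m\}}$. These are generalized characteristics of $\{H=0\}$, oriented so that $p_m$ decreases. The following lemma is the heart of the construction.

\begin{lemma}\label{lem:desc}
A descending curve that starts in $Y$ stays in $Y$ as long as $p_m\ge0$.
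\end{lemma}

\begin{proof}
We compute three kinds of derivatives. Each is affine in each of the gradients involved. So to find its sign we may assume that $\xi=\xi(\theta)$ and $\xi'=\xi(\theta')$ for minimizers $\theta,\theta'$. Put $d=\theta-\theta'$.

First, $\dot p_k=-(Ld)_k>0$ for $k>m$, by~\eqref{eq:signs}.

Second, stationarity in~\eqref{eq:G} gives $2\pi\langle z_j,i\xi_j\rangle=-(L\theta)_j$ for $j<m$, and likewise for $\theta'$. Hence $\dot\rho=-\sum_{l\ge1}(Ld)_l=(Ld)_0<0$.

Third, let $\{m\}\subsetneq A\subsetneq E_{m-1}$, and let $\xi''=\xi(\theta'')$ for a minimizer $\theta''$ of $G_A$. We apply~\eqref{eq:chain} to $G_\varnothing$ with the same $\xi$ as in~\eqref{eq:desc}. This gives
$$
\frac d{ds}(G_A-G_\varnothing)=\sum_{j<m}\big(\langle\xi_j,i\xi_j'\rangle+\langle\xi_j',i\xi_j''\rangle+\langle\xi_j'',i\xi_j\rangle\big),
$$
which is indeed affine in each of $\xi,\xi',\xi''$. By Lemma~\ref{lem:order}, $\theta_j\ge\theta_j'\ge\theta_j''\ge\theta_j-1$. Let $\alpha,\beta,\gamma\ge0$ be the three consecutive differences, multiplied by $2\pi$, so that $\alpha+\beta+\gamma=2\pi$. The $j$th summand equals
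$$
R_j^2(\sin\alpha+\sin\beta+\sin\gamma)=4R_j^2\sin\frac\alpha2\sin\frac\beta2\sin\frac\gamma2\ge0.
$$
So the inequalities $G_A\ge G_\varnothing$ with $A\ni m$ persist along the curve. By Lemma~\ref{lem:fiber}, the curve stays over $C$.
\end{proof}

\subsection*{Opening the slit}
We need a planar isotopy of the kind used in~\cite{KT}.

\begin{lemma}\label{lem:plane}
For small $\eps>0$ there is a Hamiltonian isotopy $g_\eps^s$ of $\C$, $s\in[0,1]$, supported in the $3\eps$-neighborhood of the ray $\R_{\ge0}$, such that $|g_\eps^s(z)|\le|z|+3\eps$ and $g_\eps^1(z)\notin\R_{\ge0}$ for $|z|<1$.
\end{lemma}

\begin{proof}
Let $\alpha:\R\to[0,1]$ be supported in $(-2\eps,2)$ and equal to $1$ on $[-\eps,1]$. Let $\beta$ be supported in $(-\eps,\eps)$, with $\beta(0)=0$, $\beta'(0)=1$ and $\beta'\ge-\eps$. Take the flow of $(\dot x,\dot y)=(-\alpha(x)\beta'(y),\alpha'(x)\beta(y))$. It preserves the real axis and moves its points in $[-\eps,1]$ to the left with unit speed. Moreover, $\dot x\le\eps$ everywhere.
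\end{proof}

\begin{proposition}\label{prop:step}
Suppose that $Y$ is compact. Let $U$ be a neighborhood of $Y$, and let $Z\subset Y\cap\{f-1<t<f,\ p_m>0\}$ be compact. Then there is an embedding $\varphi_m:W_m(Y)\to U$ with $\varphi_m\circ W_m=\id$ on $Z$.
\end{proposition}

\begin{proof}
Let $F$ be the compact set obtained from $Y\cap\{p_m=0\}$ by allowing $t$ to take any value in $[f(b)-1,f(b)]$. We first embed $W_m(Y)$ near $Y\cup F$, and then push $F$ toward $Y$.

\emph{Step 1.} Let $H_\eps$ be a mollification of $H$ at scale $\eps$. Its gradient is bounded uniformly in $\eps$, and $\partial_tH_\eps\ge\kappa$. So its zero set is a smooth graph $t=f_\eps(b)$. The functions $f_\eps$ are uniformly Lipschitz and converge to $f$.

Let $\Phi_\eps$ be the time-one map of the Hamiltonian $-p_mf_\eps(b)$ on $M_{m-1}$. It preserves $p_m$ and commutes with translations in $t$. It maps $\{t=0\}$ onto $\{H_\eps=0\}$, sending lines parallel to the $p_m$-axis to characteristics. Let $\widehat\Phi_\eps$ be the time-one map of $-\pi|z_m|^2f_\eps(b)$ on $M_m$. Then $W_m\Phi_\eps=\widehat\Phi_\eps W_m$.

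Put $\nu_\eps=w^{-1}\circ g_\eps^1$, where $w^{-1}$ takes values in $(-1,0)\times(0,\infty)$. Define the symplectic embedding
$$
\psi_\eps=\Phi_\eps\circ(\id\times\nu_\eps)\circ\widehat\Phi_\eps^{-1}:\ \{|z_m|<1\}\to M_{m-1},
$$
where $\nu_\eps$ acts on the coordinate $z_m$.

For $y\in Y$, put $(u',p')=\nu_\eps(w(t-f_\eps(b),p_m))$. Then $-1<u'<0$ and $0<p'\le p_m+O(\eps)$. The point $\psi_\eps(W_my)$ is obtained from $y$ in three moves:
\begin{itemize}
\item change $t$ to $f_\eps(b)$;
\item follow the characteristic of $\{H_\eps=0\}$ until $p_m=p'$;
\item add $u'$ to $t$.
\end{itemize}

We claim that if $\eps\to0$ and $y_\eps\to y$ in $Y$, then every limit point of $\psi_\eps(W_my_\eps)$ lies in $Y\cup F$. There are three cases for $y$.

If $f-1<t<f$ and $p_m>0$, then $\psi_\eps W_m$ is the identity near $y$ for small $\eps$. In particular, it is the identity on $Z$ for small $\eps$.

If $p_m=0$, then $p'\to0$. The length of the second move tends to zero, and the limit point lies in $F$.

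In the remaining case, $p_m>0$ and $t\in\{f-1,f\}$. By Lemma~\ref{lem:fiber}, the first move ends, in the limit, at a point of $Y\cap\{H=0\}$. In the second move $p_m$ increases by at most $O(\eps)$, and the characteristic has bounded length. The gradient of $H_\eps$ is an average of elements of $\partial G_\varnothing-\partial G_{\{m\}}$ at nearby points. By the closure theorem for upper semicontinuous differential inclusions with compact convex values~\cite{AC}, a subsequence of these characteristics converges to a descending curve, possibly of length zero. By Lemma~\ref{lem:desc}, this curve ends in $Y\cap\{H=0\}$. By Lemma~\ref{lem:fiber}, the third move then stays in $Y$.

Thus $\psi_\eps(W_m(Y))$ lies in any given neighborhood of $Y\cup F$ for small $\eps$.

\emph{Step 2.} Let $C^\pm=\{(b,t\pm s):(b,t)\in C,\ s\ge0\}$. By Lemma~\ref{lem:fiber}, these sets are closed and $C^+\cap C^-=C$. Choose smooth functions $\chi_\pm(b,t)\ge0$ with zero sets exactly $C^\pm$. Let $\Theta^s$ be the flow of the Hamiltonian $p_m(\chi_--\chi_+)$, cut off away from $Y\cup F$.

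The functions $\chi_\pm$ and their gradients vanish on $C$, so $\Theta^s$ fixes $Y$ pointwise. On $F$ the flow changes only $t$, with $\dot t=\chi_+-\chi_-$. So it contracts each segment $[f(b)-1,f(b)]$ toward its part over $C$. The compact sets $\Theta^s(Y\cup F)$ therefore decrease to $Y$, and $\Theta^s(Y\cup F)\subset U$ for some $s$. For small $\eps$, the map $\varphi_m=\Theta^s\circ\psi_\eps$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
Put $Z_m=W_m\cdots W_1(Z)$ and $Z_0=Z$. We first find $R_*$ such that, whenever all $R_j\ge R_*$, we have $G^m_\varnothing<G^m_A$ on $Z_m$ for all $m$ and all nonempty $A\subsetneq E_m$.

Consider the image of $(q,p)\in Z$, and add $\sum_jR_j|z_j|$ to both functions. The first becomes at most $Q(q)$. The $|z_j|$ are bounded away from zero on $Z_m$. So as $\min_jR_j\to\infty$, the second tends, uniformly on $Z$, to
$$
\min\{Q(q-v):v\in\Z^E,\ v|_{E_m}=\one_A\}.
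$$
This exceeds $Q(q)$ by Fact~\ref{fact:voronoi}, so $R_*$ exists. The strict inequalities show that $Z_{m-1}$ satisfies the hypothesis of Proposition~\ref{prop:step}.

Start with $U_0=U$. Suppose $R_1,\dots,R_{m-1}$ and an open set $U_{m-1}\supset Y_{m-1}$ have been chosen. Proposition~\ref{prop:step} gives an open set $U_m\supset W_m(Y_{m-1})$ and an embedding $\varphi_m:U_m\to U_{m-1}$. By Lemma~\ref{lem:close}, we can choose $R_m\ge R_*$ with $Y_m\subset U_m$. Since $Y_n=\overline B$, the composition $\varphi=\varphi_1\circ\dots\circ\varphi_n$ is as required.

For a segment $L_\tau$, treat $\tau$ as an additional coordinate that none of the flows changes, and extend $L_\tau$ by constants outside $[0,1]$. Mollify $H$ in $\tau$ as well, and choose $\chi_\pm$ as smooth functions of $(\tau,b,t)$. The bounds above are uniform in $\tau$, and the sets $\partial G_A$ are upper semicontinuous in $(\tau,b,t)$. So the compactness arguments apply to the total spaces. They give $R_m$, $\eps$ and $s$ independent of $\tau$.
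\end{proof}

\section{From embeddings to a symplectomorphism}\label{sec:exact}

We use a standard back-and-forth argument; compare~\cite[\S4]{LMS}. It rests on extension after restriction~\cite{Sch}: an isotopy of embeddings of a compact convex set into an open set $X$ is induced by a compactly supported Hamiltonian isotopy of $X$.

\begin{lemma}\label{lem:bf}
Let $X,X'\subset\R^{2n}$ be open and convex. Consider embeddings of compact convex subsets of $X$ into $X'$, and of compact convex subsets of $X'$ into $X$. Suppose that a nonempty class of them, closed under isotopy, is declared \emph{good}, and has the following property. For every good $\phi:D\to X'$ and every compact convex $D'$ with $\phi(D)\subset D'\subset X'$, there is a good $\psi:D'\to X$ such that $\psi\phi$ is isotopic in $X$ to the inclusion. Suppose that the same holds with $X$ and $X'$ interchanged. Then $X$ and $X'$ are symplectomorphic.
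\end{lemma}

\begin{proof}
By extension after restriction, $\psi$ can be chosen with $\psi\phi=\id$ on $D$. Alternating between the two sides, we obtain exhaustions $D_k$ of $X$ and $D_k'$ of $X'$, together with good embeddings $\phi_k:D_k\to D_k'$ and $\psi_k:D_k'\to D_{k+1}$. They satisfy $\psi_k\phi_k=\id$ and $\phi_{k+1}\psi_k=\id$. Then $\phi_{k+1}$ extends $\phi_k$, and the union of the $\phi_k$ is a symplectomorphism $X\to X'$.
\end{proof}

For $K\in\mathcal P_E$ we regard $X_K=\inte(K\times\triangle)$ as a subset of $B$ by means of $w$. Convexity in $X_K$ refers to the coordinates $(q,p)$.

\begin{lemma}\label{lem:path}
Let $K_0,K_1\in\mathcal P_E$, let $D\subset B$ be compact, and let $D_j\subset D\cap X_{K_j}$ be compact and convex. Then there is an isotopy $\iota_\tau:D\to B$, $\tau\in[0,1]$, such that $\iota_j(D)\subset X_{K_j}$ and $\iota_j=\id$ near $D_j$ for $j=0,1$.
\end{lemma}

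\begin{proof}
Choose $r<1$ with $D\subset\sqrt r\,B$. Choose $\lambda\in(r,1)$ and $\delta>0$ with $r/\lambda+n\delta<1$, and put
$$
\Gamma(q,p)=\big(\lambda q,\ \lambda^{-1}p+(\delta,\dots,\delta)\big).
$$
This symplectic map sends $P_L\times r\triangle$ into $X_{P_L}$ for every positive $L$. Choose positive $L_0,L_1$ with $P_{L_j}$ so close to $K_j$ that $\lambda P_{L_j}\subset\inte K_j$ and $D_j\subset\inte(P_{L_j}\times r\triangle)$.

Apply Theorem~\ref{thm:embed} to the segment from $L_0$ to $L_1$, after the rescaling $p\mapsto rp$, $z\mapsto\sqrt r z$, which commutes with $w$. We get embeddings $\varphi_\tau$ of $D$ with the following properties:
\begin{itemize}
\item $\Gamma\varphi_\tau(D)\subset X_{P_{L_\tau}}$ for all $\tau$;
\item $\Gamma\varphi_j(D)\subset X_{K_j}$ for $j=0,1$;
\item $\varphi_j=\id$ near $D_j$ for $j=0,1$.
\end{itemize}
Then $w\Gamma\varphi_\tau$ is an isotopy in $B$. Near $D_j$, its end $\tau=j$ equals $\Gamma$. This is isotopic to the inclusion within $X_{K_j}$, by letting $\lambda\to1$ and $\delta\to0$. Extension after restriction lets us prolong the isotopy at both ends so that it becomes the identity near $D_j$.
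\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simplex}, (2)$\Rightarrow$(3)]
By scaling and translating, we may assume $K\in\mathcal P_E$. We make two observations.

(a) \emph{Every compact $D\subset B$ can be isotoped within $B$ into $X_K$.} Indeed, $\square\in\mathcal P_E$, and $X_\square$ is the ball with the sets $\{z_j\in\R_{\le0}\}$ removed. For small $\eps$, applying $z\mapsto-g_\eps^s(-z)$ in every coordinate moves $D$ into $X_\square$ within $B$. Then Lemma~\ref{lem:path}, with $K_0=\square$ and $K_1=K$, moves it on into $X_K$.

(b) \emph{Two embeddings of a compact set into $X_K$ that are isotopic in $B$ are isotopic in $X_K$.} Indeed, compose the isotopy with the map $\iota_1$ of Lemma~\ref{lem:path}. Here we take $K_1=K$, a set $D_1$ containing both images, and a set $D$ containing the whole isotopy.

Now apply Lemma~\ref{lem:bf} to $X_K$ and $B$. Call an embedding good if it is isotopic in $B$ to the inclusion. Given a good $\phi:D\to B$ and a set $D'\supset\phi(D)$, observation (a) supplies a good $\psi:D'\to X_K$. Then $\psi\phi$ is isotopic to the inclusion in $B$, and so in $X_K$ by (b). In the other direction we use the inclusion $X_K\subset B$. Hence $X_K$ is symplectomorphic to $B$.
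\end{proof}

The theorem also determines the Gromov width of some products that are not equality cases, such as a Euclidean ball times a regular simplex.

\begin{corollary}\label{cor:sym}
Let $T$ be a regular simplex centered at the origin, and let $K$ be a convex body invariant under the symmetries of $T$. Then the Gromov width of $K\times T$ equals $c_{HZ}(K\times T)$.
\end{corollary}

\begin{proof}
We may assume that $T=\triangle$, that $K\subset V_E$ is invariant under permutations of $E$, and that $c_{HZ}=1$. Then $K$ contains a translate of each $\sigma_\prec$. The cyclic shift of $E$ along $\prec$ maps $\sigma_\prec$ to a translate of itself and fixes only the origin. Averaging over the powers of this shift, we see that $K$ contains the translate of $\sigma_\prec$ with barycenter $0$.

The vertices of these translates are the permutations of $\frac1{n+1}(0,1,\dots,n)$. Their convex hull is $P_L$ for equal weights. Hence $K\times\triangle\supset X_{P_L}\cong B$, and the Gromov width is at least $1$. It never exceeds $c_{HZ}$.
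\end{proof}

\section{Equality cases for a parallelotope}\label{sec:cube}

For $m_1,\dots,m_n,o\in\R^n$ and $\xi\in[-2,2]^n$, put
$$
I_j=m_j+[-\tfrac12,\tfrac12]e_j,\qquad
\Delta(o,\xi)=\det\big(e_j+\xi_j(m_j-o)\big)_{j=1}^n,
$$
where the listed vectors are the columns of the matrix.

\begin{theorem}\label{thm:cube}
Let $K\subset\R^n$ be a convex body. The following are equivalent.
\begin{enumerate}
\item $K\times\square$ attains equality in~\eqref{eq:vit}.
\item Up to scaling, $K=\conv(I_1\cup\dots\cup I_n)$ for some $m_1,\dots,m_n$ such that $\Delta\ge0$ on $K\times[-2,2]^n$.
\item $\inte(K\times\square)$ is symplectomorphic to an open Euclidean ball.
\end{enumerate}
\end{theorem}

When the segments $I_j$ have a common point, $K$ is a distorted cross-polytope, and nearly filling embeddings of balls are known~\cite{LMS,HLS}. For $n\ge3$, the segments in (2) need not meet.

\begin{proof}
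Again (3)$\Rightarrow$(1) is clear.

(1)$\Rightarrow$(2). Scale $K$ so that the capacity is $1$ and $\vol K=1/n!$. By Theorem~\ref{thm:billiard}, $K$ contains segments $I_1,\dots,I_n$. As in~\cite{Bal}, we use the Rogers--Shephard inequality~\cite{RS}: a convex set containing $I_j$ has volume at least $1/n$ times the volume of its projection $\pr_j$ along $e_j$. By induction, any convex set containing all the $I_j$ has volume at least $1/n!$. So $K=\conv\bigcup I_j$, and $\vol\pr_jK=1/(n-1)!$ for each $j$.

We show by induction on $n$ that $\Delta\ge0$ for any body of volume $1/n!$ containing all the $I_j$. Since $\Delta$ is affine in $o$, it suffices to take $o\in I_j$. Then the $j$th column is a nonnegative multiple of $e_j$. The complementary minor is the corresponding determinant for $\pr_jK$, which is nonnegative by induction. For $n=1$ it equals $1$.

(2)$\Rightarrow$(3). Assume $0\in\inte K$. The function $\Delta(0,\xi)$ is nonnegative, affine in each $\xi_j$, and equal to $1$ at $\xi=0$. So it is positive on $(-2,2)^n$. For small $\eps>0$, consider the smooth proper convex function
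$$
h(y,p)=\sqrt{(2-\eps)^2y^2+\eps^2}+\eps\,\frac{\cosh(p/\eps)}{\cosh(1/(2\eps))}
$$
on the plane. Put $h_j=h(y_j,p_j)$ and $\xi_j=\partial_yh(y_j,p_j)$, so that $|\xi_j|\le2-\eps$. Define
$$
\Psi(y,p)=\Big(y+\sum_jh_jm_j,\ p\Big).
$$
For fixed $p$, its Jacobian matrix $\mathcal J$ has columns $e_j+\xi_jm_j$, and so ranges over a compact set of invertible matrices. By Hadamard's theorem, $\Psi$ is a diffeomorphism of $\R^{2n}$.

Let $\Xi$ move each point $(y_j,p_j)$ along the Hamiltonian flow of $h$ for time $t_j=\langle m_j,p\rangle$. Then
$$
\Xi^*\omega=\omega+\sum_jdt_j\wedge dh_j=\Psi^*\omega.
$$
So $\Xi$ is a local diffeomorphism. It preserves the proper function $\sum h_j$, hence is a diffeomorphism. Thus $\phi_\eps=\Psi\Xi^{-1}$ is a symplectomorphism of $\R^{2n}$. It maps the convex set $U^0_\eps=\{\sum h_j<1\}$ onto $U_\eps=\{G<1\}$, where $G=(\sum h_j)\circ\Psi^{-1}$.

For $o\in K$, the derivative of $G$ along $(o,0)$ is
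$$
\xi^{\mathsf T}\mathcal J^{-1}o=1-\Delta(o,\xi)/\Delta(0,\xi)\le1.
$$
Taking $o=m_j$, we conclude that
$$
U_\eps=\Big\{\Big(y+\sum_j\mu_jm_j,\ p\Big):\ \mu_j\ge h(y_j,p_j),\ \sum_j\mu_j<1\Big\}.
$$
So $U_\eps$ is convex too. As $\eps\to0$, the function $h$ tends to $2|y|$ for $|p|\le\frac12$ and to $+\infty$ otherwise. Hence, in the Hausdorff metric,
$$
U_\eps\to X=\inte(K\times\square),\qquad
U^0_\eps\to X^0=\Big\{2\sum|y_j|<1\Big\}\times\inte\square.
$$

We apply Lemma~\ref{lem:bf} to $X^0$ and $X$. Put $\phi_{\eps,s}(x)=s\phi_\eps(x/s)$. Call an embedding $D\to X$ good if it is isotopic in $X$ to some $\phi_{\eps,s}|_D$ with $s<1$, where $D\subset sU_\eta^0$ and $sU_\eta\subset\sqrt s\,X$ for all $\eta\le\eps$. Define good embeddings in the other direction in the same way, using the inverse maps.

Let $\phi:D\to X$ be good, and let $D'\supset\phi(D)$. Choose $s_1\in(s,1)$, and then $\eps_1\le\eps$, so that for all $\eta\le\eps_1$:
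\begin{itemize}
\item $s_1U_\eta$ contains $D'$, the set $\sqrt s\,\overline X$, and the isotopy from $\phi$ to $\phi_{\eps,s}|_D$;
\item $s_1U^0_\eta\subset\sqrt{s_1}\,X^0$.
\end{itemize}
Then $\psi=\phi_{\eps_1,s_1}^{-1}|_{D'}$ is good. First change $\eps$ to $\eps_1$, and then $s$ to $s_1$. This gives an isotopy from $\phi$ to $\phi_{\eps_1,s_1}|_D$ inside $s_1U_{\eps_1}$. So $\psi\phi$ is isotopic to the inclusion in $X^0$. The other direction is symmetric, and therefore $X\cong X^0$.

The domain $X^0$ does not depend on $K$. The simplex $\triangle$ has volume $1/n!$ and contains the segments $[0,e_j]$, so it satisfies (2). Finally, $(q,p)\mapsto(-p,q)$ maps $\triangle\times\square$ onto $\square\times\triangle$, whose interior is a ball by Theorem~\ref{thm:simplex}. Hence $X\cong X^0\cong B$.
\end{proof}

The following stronger statement would imply inequality~\eqref{eq:vit} for both families. Our methods do not settle it.

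\begin{question}\label{q:strong}
Let $T$ be a simplex or a parallelotope. Does the Gromov width of $K\times T$ equal $c_{HZ}(K\times T)$ for every convex body $K$?
\end{question}

\end{document}
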